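\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title{Connected Julia sets of complex H\'enon maps and the solenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a complex H\'enon map of degree $d$ with $|\mathrm{Jac}(f)|\le 1$ and connected Julia set. Bedford and Smillie showed that the B\"ottcher function induces a semiconjugacy from $J^-\setminus K^+$ onto the complex solenoid, and that for hyperbolic maps it is a finite covering. We prove that this covering always has degree one. We also prove, without any hyperbolicity assumption, that the semiconjugacy is a conjugacy whenever $|\mathrm{Jac}(f)|\le d^{-1/4}$.

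For the remaining dissipative maps we show that its fibers are the connected components of the B\"ottcher slices of $J^-$.
\end{abstract}

\section{Introduction}

When a polynomial of degree $d$ has a connected Julia set, its B\"ottcher coordinate conjugates the dynamics on the basin of infinity to $z\mapsto z^d$ on $\{|z|>1\}$. An external ray is therefore determined by its angle. The combinatorial study of polynomials starts from this fact.

Let $f$ be a complex H\'enon map of degree $d$ and Jacobian $\delta$. Passing to the inverse if necessary, we may suppose that $|\delta|\le1$. Write $K^\pm$ for the sets of points with bounded forward and backward orbit, $J^\pm=\partial K^\pm$, and $J=J^+\cap J^-$. The part of the basin of infinity is now played by
$$
J^-_+=J^-\setminus K^+ ,
$$
and the part of $\{|z|>1\}$ by the complex solenoid
$$
\Sigma_+=\{(z_n)_{n\in\Z} : |z_0|>1,\ z_{n+1}=z_n^d\}.
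$$
Bedford and Smillie \cite{BS6} proved that if $J$ is connected, then the B\"ottcher function $\varphi^+$ extends to $J^-_+$. The map
$$
\Phi:J^-_+\to\Sigma_+,\qquad \Phi(p)=\big(\varphi^+(f^n(p))\big)_{n\in\Z},
$$
semiconjugates $f$ to the shift, and the arguments of its coordinates give each external ray an angle in the real solenoid.

This leaves the question whether $\Phi$ is injective, that is, whether a ray is determined by its angle. For hyperbolic maps it was shown in \cite{BS7} that $\Phi$ is a covering of finite degree, and a conjugacy with the shift was obtained by modifying $\Phi$. The degree itself was not determined, and as far as we know this question has remained open; see \cite{I} for a survey of the subject. Explicit models for the dynamics are available for small perturbations of hyperbolic polynomials \cite{HO2} and of parabolic quadratic polynomials \cite{RT}. For general non-hyperbolic maps we know of no bound on the fibers of $\Phi$, however small the Jacobian.

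We will prove the following.

\begin{theorem}\label{main}
Let $f$ be a H\'enon map with $|\delta|\le 1$ and connected Julia set. Suppose that $f$ is hyperbolic, or that
$$
|\delta|\le d^{-1/4}.
$$
Then $\Phi:J^-_+\to\Sigma_+$ is a homeomorphism.
\end{theorem}

The second case contains all substantially dissipative maps, those with $|\delta|<d^{-2}$. For quadratic maps it allows $|\delta|\le0.84$. Reading off the properties of the solenoid gives:

\begin{corollary}
Let $f$ be as in Theorem \ref{main}. Then there is exactly one external ray of each angle, $f^n$ fixes exactly $d^n-1$ rays, and the level sets of $\varphi^+$ in $J^-_+$ are Cantor sets. Any two such maps of equal degree are conjugate on $J^-_+$ by a homeomorphism that preserves $\varphi^+$.
\end{corollary}

We do not know whether $\Phi$ is injective for non-hyperbolic maps with $|\delta|>d^{-1/4}$. In the dissipative case only one obstruction remains, namely a nontrivial continuum in a level set of $\varphi^+$:

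\begin{theorem}\label{fibers}
Let $f$ be a H\'enon map with $|\delta|<1$ and connected Julia set. Then the fibers of $\Phi$ are the connected components of the sets $\{p\in J^-_+:\varphi^+(p)=z\}$.
\end{theorem}

Our approach comes from the work of Guerini and Peters \cite{GP} on the equality $J=J^\star$. They use a normal family of parametrizations normalized by a Green's function, and study \emph{bridges}: large connected sets in the stable direction on which $G^-$ stays bounded. Backward iteration and a normal limit turn a hypothetical bad point into a bridge, and substantial dissipativity rules out bridges by Wiman's Theorem. This use of Wiman's Theorem goes back to \cite{DL1} and \cite{LP}. A related argument shows that hyperbolic maps with $|\delta|\le 1/d$ have totally disconnected stable slices \cite{DL2}.

We apply this scheme to the level sets of $\varphi^+$, which take the place of the stable manifolds and exist for every map. Suppose that two points of a fiber of $\Phi$ lie in different components of a level set. We show that the height of the lowest bridge between two parts of a level set is a superharmonic function of $\log\varphi^+$. An extremal choice makes this function harmonic, and backward iteration then produces, in the limit, a half-plane in $K^+$ which dissipative maps cannot have. If instead the two points lie in one component, there is a bridge of height zero. We exclude it by a length--area estimate, which replaces Wiman's Theorem and is the source of the exponent $1/4$.

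Section \ref{section:background} contains background and introduces the family of parametrizations. Half-planes are treated in section \ref{section:halfplanes}, and bridges in section \ref{section:bridges}, where Theorem \ref{fibers} is proved. Theorem \ref{main} is proved in section \ref{section:proof}. Its hyperbolic case does not use sections \ref{section:halfplanes} and \ref{section:bridges}.

\section{Unstably connected H\'enon maps}\label{section:background}

\noindent{\bf H\'enon maps.} By a H\'enon map we mean a composition $f=h_m\circ\dots\circ h_1$, where
$$
h_i(x,y)=(p_i(x)-\delta_iy,\,x),
$$
$p_i$ is monic of degree $d_i\ge2$, and $\delta_i\neq0$. Its degree is $d=\prod d_i$ and its Jacobian is $\delta=\prod\delta_i$. The inverse of $f$ is affinely conjugate to a map of the same form \cite{FM}. We call $f$ hyperbolic if $J$ is a hyperbolic set.

The following facts can be found in \cite{FM}, \cite{BS1} and \cite{HO1}. The Green's functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The sets $\{G^+\le a,\ G^-\le b\}$ are compact. If $|\delta|\le1$ then $J^-_+=K^-\setminus K^+$. For large $R$ the set $V^+=\{|x|>\max(|y|,R)\}$ is forward invariant and carries a holomorphic function $\varphi^+$ with
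$$
\varphi^+\circ f=(\varphi^+)^d,\qquad \log|\varphi^+|=G^+,\qquad \varphi^+=x+O(1).
$$

We write $\HH_r=\{t\in\C:\re t>r\}$ and $\HH=\HH_0$. For large $\re t$ put
$$
D_t=\{(x,y)\in V^+:\varphi^+(x,y)=e^t,\ |y|<\tfrac14e^{\re t}\},\qquad X_t=K^-\cap D_t ,
$$
and let $\nu_t=\frac1{2\pi}\Delta(G^-|_{D_t})$, a measure on $X_t$. The coordinate $w$ in the next lemma is essentially that of \cite{HO1}.

\begin{lemma}\label{discs}
There exists $r_0>0$ such that for $t\in\HH_{r_0}$ the set $D_t$ is a graph over a disk in the $y$-axis, depending holomorphically on $t$, and the following hold.
\begin{itemize}
\item[(i)] $f(\overline{D_t})\subset D_{d\cdot t}$, and every point of $K^-$ with $G^+>r_0$ lies in some $D_t$.
\item[(ii)] $G^->\frac34\re t$ on $\partial D_t$. The set $X_t$ lies in the subdisk $\{|y|\le3e^{\re t/2}\}$, on which $G^-<\frac23\re t$.
\item[(iii)] $\nu_t$ is a probability measure.
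\item[(iv)] There is a holomorphic function $w$ on $\bigcup D_t$, injective on each $D_t$, with $w=e^ty\,(1+o(1))$ as $\re t\to\infty$ and $\dd x\wedge\dd y=\dd t\wedge\dd w$. For $p,p'\in D_t$,
\begin{equation}\label{affine}
w(f(p))-w(f(p'))=\frac\delta d\,\big(w(p)-w(p')\big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By Rouch\'e's Theorem and the Cauchy estimates, the equation $\varphi^+=e^t$ has a unique solution $x=x(t,y)=e^t+O(1)$, and $\partial x/\partial t=e^t(1+o(1))$. On $\overline{D_t}$ the second coordinate of $f$ is $O(|x|^{d/2})$, which gives the first part of (i).

If $|y|$ is large and $|y|^2\ge4|x|$, then $h_m^{-1}(x,y)=(y,y')$ with $|y'|$ comparable to $|y|^{d_m}$, and hence $G^-(x,y)=\log|y|+O(1)$. Together with the maximum principle this gives (ii) and the rest of (i). The same estimate on the annulus $3e^{\re t/2}<|y|<\frac14e^{\re t}$ shows that $\nu_t$ has mass $1+O(1/\re t)$. This mass is a period of the closed form $\dd^cG^-$, so it does not depend on $t$, and (iii) follows.

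Let $w=\int_0^y(\partial x/\partial t)\,\dd y$. Its derivative in $y$ is $e^t(1+o(1))$ on a convex domain, so $w$ is injective on $D_t$. Since $f$ multiplies $t$ by $d$ and $\dd t\wedge\dd w$ by $\delta$, we obtain \eqref{affine}.
\end{proof}

For $\re t>d^nr_0$ it follows from (i) that
\begin{equation}\label{pieces}
X_t=\bigsqcup_{k\in\Z/d^n\Z}f^n(X_{t_k}),\qquad t_k=\frac{t+2\pi ik}{d^n}.
\end{equation}
We call $f^n(X_{t_k})$ the \emph{piece} of depth $n$ and index $k$. The restriction of $\nu_t$ to it equals $d^{-n}f^n_*\nu_{t_k}$.

\begin{definition}
A H\'enon map is \emph{unstably connected} if for some saddle point $p$ the set $W^u(p)\cap K^+$ has no compact component in the intrinsic topology of $W^u(p)\cong\C$.
\end{definition}

We use the following results of Bedford and Smillie. Parts (i)--(iii) are from \cite{BS6}, and part (iv) is from \cite{BS7}.

\begin{theorem}\label{BS}
Let $f$ be a H\'enon map with $|\delta|\le1$.
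\begin{itemize}
\item[(i)] $J$ is connected if and only if $f$ is unstably connected.
\item[(ii)] If $|\delta|<1$ then $f^{-1}$ is not unstably connected.
\item[(iii)] If $f$ is unstably connected then $\varphi^+$ extends continuously to $J^-_+$, with $\varphi^+\circ f=(\varphi^+)^d$. Moreover $J^-_+$ has an $f$-invariant lamination by Riemann surfaces, and on each leaf $\varphi^+$ is a holomorphic universal covering of $\{|z|>1\}$.
\item[(iv)] If $f$ is unstably connected and hyperbolic then $\Phi$ is a covering of finite degree.
\end{itemize}
\end{theorem}

\noindent{\bf The family of parametrizations.} For the rest of this section suppose that $|\delta|\le1$ and that $J$ is connected. Let $\Psi$ be the set of conformal parametrizations $\psi:\HH\to J^-_+$ of leaves satisfying
$$
\varphi^+(\psi(t))=e^t,\qquad\text{so that}\qquad G^+(\psi(t))=\re t .
$$
We give $\Psi$ the topology of locally uniform convergence, and for $A\subset\Psi$ we write $A(t)=\{\psi(t):\psi\in A\}$.

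\begin{lemma}\label{compact}
The space $\Psi$ is compact. For each $t\in\HH$ the map $\psi\mapsto\psi(t)$ is a homeomorphism onto $\{p\in J^-_+:\varphi^+(p)=e^t\}$, a set which equals $X_t$ when $\re t>r_0$.
\end{lemma}

\begin{proof}
Evaluation is continuous, and it is bijective by Theorem \ref{BS}(iii). The family $\Psi$ is normal because $G^\pm\circ\psi$ are locally uniformly bounded. Suppose that $\psi_n\in\Psi$ converge to a map $\psi$. Fix $t_1\in\HH_{r_0}$ and take $\psi_0\in\Psi$ with $\psi_0(t_1)=\psi(t_1)$. On $\HH_{r_0}$ each function $y\circ\psi_n-y\circ\psi_0$ vanishes identically or nowhere. By Hurwitz's Theorem $\psi=\psi_0$.
\end{proof}

The translation $T\psi(t)=\psi(t+2\pi i)$ is a homeomorphism of $\Psi$. For $n\ge0$ and $0\le k<d^n$ we define embeddings $F_{n,k}:\Psi\to\Psi$ by
$$
F_{n,k}\psi(t)=f^n\Big(\psi\Big(\frac{t+2\pi ik}{d^n}\Big)\Big).
$$
They satisfy $F_{n,k}\circ F_{n',k'}=F_{n+n',\,k+d^nk'}$. The image $Z_{n,k}=F_{n,k}(\Psi)$ consists of those $\psi$ for which $\varphi^+(f^{-n}(\psi(t)))=e^{(t+2\pi ik)/d^n}$. We call it a \emph{cylinder} of depth $n$. The cylinders of a given depth form a partition of $\Psi$ into clopen sets, and $T$ permutes them.

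A \emph{fiber} of $\Psi$ is the intersection of a nested sequence of cylinders, one of each depth. The fibers of $\Phi$ are exactly the sets $Y(t)$ with $Y$ a fiber of $\Psi$. In particular $\Phi$ is onto. It is also continuous and proper, so it is a homeomorphism if and only if every fiber of $\Psi$ is a single point.

If $A\subset \Psi$ is clopen then $\nu_t(A(t))$ is a period of $\dd^cG^-$, and hence independent of $t$. For large $\re t$ the sets $Z_{n,k}(t)$ are the pieces \eqref{pieces}. Therefore
\begin{equation}\label{mass}
\nu_t(Z_{n,k}(t))=d^{-n}\qquad\text{for all }t\in\HH_{r_0}.
\end{equation}

\section{Half-planes in $K^-$}\label{section:halfplanes}

In this section $f$ is an arbitrary H\'enon map, with no condition on $\delta$ or on $J$. The result will later be applied to the inverse of a dissipative map.

\begin{definition}
A \emph{multisection} of degree $\ell\ge1$ over a domain $\Omega\subset\C$ is a holomorphic map $\chi$ from $\Omega$ to the space of unordered $\ell$-tuples of points of $\C^2$.
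\end{definition}

The graph of a multisection is an analytic curve in $\Omega\times\C^2$ which is proper over $\Omega$, and each such curve defines a multisection. A locally bounded family of multisections of fixed degree is normal.

\begin{theorem}\label{halfplane}
Suppose that there is a multisection $\chi$ over $\HH$ such that $\chi(t)\subset K^-\cap\{G^+=\re t\}$ for all $t$. Then $f$ is unstably connected.
\end{theorem}

A criterion of this kind, for suitable immersed disks in $J^-_+$, is used in \cite{BS6}. We need to allow branching, and give a different proof.

\begin{lemma}\label{family}
Under the hypothesis of Theorem \ref{halfplane} there exist $r_1>r_0$ and a nonempty compact $T$-invariant family $\mathcal Y$ of multisections of fixed degree over $\HH_{r_1}$ with the following property. For every $n\ge0$ there is a continuous map $k_n:\mathcal Y\to\Z/d^n\Z$, with $k_n\circ T=k_n+1$, such that for $\re t>d^nr_1$ all points of $\chi(t)$ lie in the piece of $X_t$ of depth $n$ and index $k_n(\chi)$.
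\end{lemma}

\begin{proof}
The number of connected components of the graph of $\chi$ over $\HH_r$ is non-decreasing in $r$ and bounded. Choose $r_1>r_0$ beyond which it is constant, and replace $\chi$ by one component over $\HH_{r_1}$. The new graph is connected over every smaller half-plane.

The holomorphic function $\varphi^+e^{-t}$ has modulus one on this graph, so it is constant. After an imaginary translation of $t$ we have $\chi(t)\subset X_t$. By connectedness, the index of the piece of depth $n$ is constant on the graph over $\HH_{d^nr_1}$. It increases by one when $\chi$ is replaced by $T\chi$. These properties pass to limits, so we can take for $\mathcal Y$ the closure of $\{T^j\chi:j\in\Z\}$.
\end{proof}

Fix a $T$-invariant probability measure $\lambda$ on $\mathcal Y$. Let $\sigma_t$ be the $\lambda$-average of the uniform probability measures on the tuples $\chi(t)$. It is $2\pi i$-periodic in $t$. Since $k_n$ is uniformly distributed, $\sigma_t$ gives mass $d^{-n}$ to each piece of depth $n$ when $\re t>d^nr_1$, just as $\nu_t$ does.

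\begin{lemma}\label{energy}
For all $t\in\HH_{r_1}$ we have $\sigma_t=\nu_t$.
\end{lemma}

\begin{proof}
We identify $D_t$ with a plane domain by means of $w$, and write $I(\alpha,\beta)=\iint\log|w-w'|\,\dd\alpha(w)\,\dd\beta(w')$. Consider
$$
E(t)=2I(\sigma_t,\nu_t)-I(\sigma_t,\sigma_t)-I(\nu_t,\nu_t).
$$
The measure $\nu_t$ has a continuous potential. Hence $E(t)\in[0,\infty]$, and $E(t)=0$ only if $\sigma_t=\nu_t$; see \cite[Lemma I.1.8]{ST}. Let $\overline E(r)$ be the mean of $E$ over a period of the line $\re t=r$. We will show that $\overline E$ is finite and concave, and that it tends to $0$ along a sequence $r\to\infty$. A non-negative concave function on a half-line is non-decreasing, so this gives $\overline E\equiv0$. The lemma then follows because both measures depend continuously on $t$.

\smallskip
\emph{The terms containing $\nu_t$.} As in \cite{D} we use the potential $U(t,w)=\int\log|w-w'|\,\dd\nu_t(w')$. The moments
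$$
\int w^j\,\dd\nu_t=\frac1{\pi i}\oint w^j\,\frac{\partial G^-}{\partial w}\,\dd w
$$
are holomorphic in $t$. Thus, locally in $t$, the function $U$ is pluriharmonic near a circle $|w|=\text{const}$ that surrounds $X_t$ in $D_t$. So is $H=U-G^-$. As $H$ is harmonic in $w$ inside the circle, the Poisson formula shows that it is smooth there. Its mixed second derivatives are harmonic in $w$ and vanish near the circle, so $H$ is pluriharmonic inside. Since $G^-=0$ on $X_t$,
$$
I(\sigma_t,\nu_t)=\int H\,\dd\sigma_t,\qquad I(\nu_t,\nu_t)=\int H\,\dd\nu_t .
$$
Both measures have holomorphic moments, so both expressions are harmonic in $t$.

\smallskip
\emph{The geometry of the pieces.} By Lemma \ref{discs}, the set $X_t$ has diameter $O(e^{3\re t/2})$, and its distance to $\partial D_t$ is at least a constant times $e^{2\re t}$. The disks $f^n(D_{t_k})$ that contain the pieces \eqref{pieces} are disjoint, and $f$ acts on them by \eqref{affine}. Consequently, if $\re t>d^{j+1}r_1$ and $P\ne P'$ are pieces of depth $j+1$ in the same piece of depth $j$, then on $P\times P'$
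\begin{equation}\label{size}
-C(j+1)\le\log|w-w'|\le C(j+1)+2d^{-j}\re t ,
\end{equation}
and the oscillation of $\log|w-w'|$ on $P\times P'$ is at most
\begin{equation}\label{osc}
C\exp\big(-\tfrac12d^{-j-1}\re t\big).
\end{equation}
Here and below $C$ denotes constants that are independent of $t$, $j$ and $n$.

\smallskip
\emph{The term $I(\sigma_t,\sigma_t)$.} Say that $(\chi,\chi')\in\mathcal Y^2$ \emph{splits at depth $j$} if the indices $k_j$ agree and the indices $k_{j+1}$ differ. These pairs form a $(T\times T)$-invariant set of positive measure at most $d^{-j}$, and almost every pair splits at some depth.

The average of $\log|w-w'|$ over $\chi(t)\times\chi'(t)$ is subharmonic on $\HH_{r_1}$, being a multiple of the logarithm of the modulus of a resultant. Average it over the pairs that split at depth $j$, and then over a period of the line $\re t=r$. We obtain a convex function $L_j(r)$ on $(r_1,\infty)$. By the upper bound in \eqref{size} its slope never exceeds $2d^{-j}$. By the lower bound, $L_j(r)\ge-C(j+1)$ for $r\ge2d^{j+1}r_1$. These two facts imply, with a larger constant, that
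\begin{equation}\label{lower}
L_j(r)\ge-C(j+1)\qquad\text{for all }r>r_1 .
\end{equation}
It follows that the mean of $I(\sigma_t,\sigma_t)$ is finite and convex in $r$. Hence $\overline E$ is finite and concave.

\smallskip
\emph{The limit.} Let $\re t=2d^nr_1$, and write $E(t)$ as the integral of $-\log|w-w'|$ against $(\sigma_t-\nu_t)\times(\sigma_t-\nu_t)$. The signed measure $\sigma_t-\nu_t$ gives mass zero to each piece of depth at most $n$. By \eqref{osc}, the pairs of points lying in different pieces of depth $n$ contribute at most
$$
C\sum_{j<n}d^{-j}\exp(-d^{n-j-1}r_1).
$$
Now consider the pairs lying in a common piece of depth $n$. There $\log|w-w'|\le C(n+1)$, so the mixed terms contribute at most $C(n+1)d^{-n}$. The term $\nu_t\times\nu_t$ obeys the same bound, by \eqref{affine} and because $I(\nu_{t'},\nu_{t'})$ is bounded on the line $\re t'=2r_1$. By \eqref{lower}, the mean contribution of $\sigma_t\times\sigma_t$ is at most $C\sum_{j\ge n}(j+1)d^{-j}$. All these bounds tend to zero, so $\overline E(2d^nr_1)\to0$.
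\end{proof}

\begin{proof}[Proof of Theorem \ref{halfplane}]
Let $p$ be a saddle point. We first observe that a germ of a curve in $K^-$ through a point $q\in W^u(p)$ is contained in the germ of $W^u(p)$ at $q$. Indeed, the backward iterates are bounded on the curve, hence equicontinuous. The backward orbits of its points near $q$ therefore eventually stay close to the orbit of $p$, and so enter the local unstable manifold after a uniform number of steps.

Suppose that $W^u(p)\cap K^+$ has a compact component. Then $W^u(p)\setminus K^+$ contains a loop $\gamma$ on which $\dd^cG^+$ has a nonzero period. After iterating forward and perturbing, we may assume that $G^+>r_1$ on $\gamma$ and that $\gamma$ avoids the critical points of $G^+|_{W^u(p)}$. Along $\gamma$ the function $t=\log\varphi^+$ is a local coordinate on $W^u(p)$, and it changes by $2\pi iN$ with $N\ne0$.

Let $q\in X_{t_0}$ be the base point of $\gamma$. Then $q$ lies in the support of $\nu_{t_0}$. For otherwise $G^-$ would vanish near $q$ in $D_{t_0}$ by the minimum principle, and by the observation $G^+$ would be constant near $q$ in $W^u(p)$. Lemma \ref{energy} now gives $\chi\in\mathcal Y$ with $q\in\chi(t_0)$.

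Let $P(t,\cdot)$ be the monic polynomial whose roots are the $y$-coordinates of $\chi(t)$, and write $W^u(p)$ near $q$ as $y=y(t)$. By the observation, $P(t,y(t))=0$ near $t_0$. Continuing this identity along $\gamma$ we find that also $P(t+2\pi iN,y(t))=0$ near $t_0$. The resultant of $P(t,\cdot)$ and $P(t+2\pi iN,\cdot)$ thus vanishes identically, so $\chi(t)$ meets $T^N\chi(t)$ for every $t$. But if $d^n>|N|$ and $\re t>d^nr_1$, these tuples lie in different pieces by Lemma \ref{family}. This is a contradiction.
\end{proof}

\section{Bridges between leaves}\label{section:bridges}

In this section we suppose that $|\delta|<1$ and that $J$ is connected. We will prove:

\begin{theorem}\label{clopen}
Every clopen subset of $\Psi$ is a finite union of cylinders.
\end{theorem}

In a compact Hausdorff space the component of a point is the intersection of its clopen neighborhoods. Theorem \ref{clopen} therefore says that the fibers of $\Psi$ are its components. In view of Lemma \ref{compact}, this is Theorem \ref{fibers}.

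\begin{definition}
Let $A\subset\Psi$ be clopen, with $A$ and $A^c=\Psi\setminus A$ both nonempty, and let $t\in\HH_{r_0}$. A \emph{bridge} for $A$ at $t$ is a path in $D_t$ from $A(t)$ to $A^c(t)$. Its \emph{height} is the maximum of $G^-$ along the path. We write $s_A(t)$ for the infimum of the heights of all bridges.
\end{definition}

The sublevel sets of $G^-|_{D_t}$ shrink to $X_t$, and $A(t)$ and $A^c(t)$ are disjoint compact sets. Together with Lemma \ref{discs}(ii) this gives
\begin{equation}\label{range}
0<s_A(t)<\tfrac23\re t .
\end{equation}
A bridge can be moved to a nearby value of $t$ by keeping its $y$-coordinate and adding short segments at its ends. Hence $s_A$ is continuous.

\begin{lemma}\label{scaling}
Let $B=F_{n,k}^{-1}(A)$ and $\theta=2\pi k/d^n$, and suppose that $B$ and $B^c$ are nonempty. Then
$$
s_B(t+i\theta)\ge d^ns_A(d^nt)\qquad\text{for all }t\in\HH_{r_0}.
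$$
\end{lemma}

\begin{proof}
We have $f^n(\psi(t+i\theta))=F_{n,k}\psi(d^nt)$. So $f^n$ maps a bridge for $B$ at $t+i\theta$ to a bridge for $A$ at $d^nt$, and divides its height by $d^n$.
\end{proof}

The next result is analogous to Hartogs' theorem on radii of convergence.

\begin{proposition}\label{superharmonic}
The function $s_A$ is superharmonic on $\HH_{r_0}$. For every $t$ the number $s_A(t)$ is a critical value of $G^-|_{D_t}$.
\end{proposition}

\begin{proof}
We work in the coordinates $(t,y)$. Let $b$ be a continuous function on an open subset of $\HH_{r_0}$, with $0<b\le s_A$. Each component of $\{G^-<b(t)\}\cap D_t$ is relatively compact in $D_t$, and meets $X_t$ by the minimum principle. It cannot meet both $A(t)$ and $A^c(t)$. Accordingly the set $\{G^-<b(t)\}$ splits into two disjoint parts $O$ and $O'$. Both are open, because paths persist when $t$ varies.

Suppose that $b(t_0)=s_A(t_0)$. On each component of $D_{t_0}\setminus X_{t_0}$ the function $G^-$ is harmonic and non-constant. So the compact set $\{G^-\le b(t_0)\}\cap D_{t_0}$ is the union of the closures of $O\cap D_{t_0}$ and $O'\cap D_{t_0}$. If these closures were disjoint, then $s_A(t_0)>b(t_0)$. Hence they have a common point $q=(t_0,y_0)$. The sublevel set is locally disconnected at $q$, so $q$ is a critical point of $G^-|_{D_{t_0}}$. This proves the second statement.

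Now suppose that $s_A$ is not superharmonic. Then on some closed disk there is a harmonic function $h_0$ with $h_0\le s_A$ on the boundary and $h_0>s_A$ somewhere inside. For small $\eta>0$ the function $s_A-h_0-\eta|t|^2$ has an interior minimum, say at $t_0$. Thus there is a harmonic function $h$ such that near $t_0$
$$
b(t):=h(t)+\eta|t-t_0|^2\le s_A(t),\qquad b(t_0)=s_A(t_0).
$$
Take $O$, $O'$ and $q$ as above. Near $q$ write $G^--h=\re F$, with $F$ holomorphic and $F(q)=0$. There
$$
O\cup O'=\{\re F<\eta|t-t_0|^2\}.
$$
Choose a small bidisk $\Delta_1\times\Delta_2$ centered at $q$ such that $y_0$ is the only zero of $F(t_0,\cdot)$ in $\overline{\Delta_2}$, and $F\ne0$ on $\overline{\Delta_1}\times\partial\Delta_2$.

For small $\varepsilon>0$ the zeros of $F+\varepsilon$ lie in $O\cup O'$. Let $P_\varepsilon(t,\cdot)$ and $Q_\varepsilon(t,\cdot)$ be the monic polynomials whose roots are the zeros of $F(t,\cdot)+\varepsilon$ in $\Delta_2$ that belong to $O$ and to $O'$ respectively. Their coefficients are bounded and holomorphic on $\Delta_1$, and their resultant has no zeros. Both have positive degree. Indeed, in a suitable local coordinate $F(t_0,\cdot)=\zeta^j$, and each sector of $\{\re\zeta^j<0\}$ contains a solution of $\zeta^j=-\varepsilon$. By the choice of $q$, one of these sectors lies in $O$ and another in $O'$.

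Let $\varepsilon\to0$ along a sequence for which the degrees are constant and $P_\varepsilon\to P$, $Q_\varepsilon\to Q$. At $t_0$ both limits have the root $y_0$. For $t\ne t_0$ the zeros of $F(t,\cdot)$ lie in $O\cup O'$, so the roots of $P$ lie in $O$ and those of $Q$ lie in $O'$. The resultant of $P$ and $Q$ therefore has an isolated zero at $t_0$, which contradicts Hurwitz's Theorem.
\end{proof}

For a positive superharmonic function $s$ on $\HH_{r_0}$, let $M(s)$ be the supremum of all $c\ge0$ such that
$$
\liminf_{r\to\infty}\,r\,s(rt)\ge c\,\re\frac1t\qquad\text{for all }t\in\HH .
$$
Clearly $M(s+s')\ge M(s)+M(s')$. Moreover
\begin{equation}\label{positive}
M(s)>0 .
\end{equation}
To see this, take a real $t_1>r_0$ and the Green's function $g(t)=\log\big|\frac{t+t_1-2r_0}{t-t_1}\big|$ of $\HH_{r_0}$. By the minimum principle $s$ dominates a positive multiple of $g$ outside a small disk around $t_1$, and $r\,g(rt)\to2(t_1-r_0)\re(1/t)$.

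Call a clopen subset of $\Psi$ \emph{irregular} if it is not a finite union of cylinders. Such a set is nonempty and has nonempty complement.

\begin{lemma}\label{extremal}
If an irregular set exists, then there are an irregular set $B$ and real constants $M>0$ and $\theta$ such that
$$
s_B(t)=M\,\re\frac1{t-i\theta}\qquad\text{for all }t\in\HH_{r_0}.
$$
\end{lemma}

\begin{proof}
We refer to the sets $F_{n,k}^{-1}(A)$ as the descendants of $A$ of depth $n$. An irregular set $A$ has an irregular descendant of every depth. By Lemma \ref{scaling} and \eqref{range} it follows that $d^ns_A(d^nt)<\re t$ on $\HH_{r_0}$, and hence $M(s_A)<\infty$.

Fix an irregular set $A_0$, and let $\mathcal F$ be the collection of its irregular descendants. We claim that $\mathcal F$ is finite. Fix a real $t_1>r_0$. By \eqref{positive} and Lemma \ref{scaling} there is a $c>0$ such that each $B\in\mathcal F$ satisfies $s_B(t)\ge c$ at some point $t$ of the segment $t_1+i[0,2\pi]$. By uniform continuity of $G^-$, the distance between $B(t)$ and $B^c(t)$ is bounded below independently of $B$. Hence so is the distance between $B$ and $B^c$ in a fixed metric on $\Psi$. A compact metric space has only finitely many such subsets, and the claim follows.

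Choose $A\in\mathcal F$ for which $M=M(s_A)$ is maximal. The irregular descendants of $A$ belong to $\mathcal F$. So we can find $B\in\mathcal F$ and sequences $n_j\to\infty$ and $k_j$ with $F_{n_j,k_j}^{-1}(A)=B$, such that $2\pi k_j/d^{n_j}$ converges to some $\theta$. Lemma \ref{scaling} and the continuity of $s_B$ give $s_B(t+i\theta)\ge M\re(1/t)$. Therefore
$$
s(t)=s_B(t)-M\,\re\frac1{t-i\theta}
$$
is non-negative and superharmonic. If it did not vanish identically it would be positive, and then $M(s_B)\ge M+M(s)>M$ by \eqref{positive}, contrary to the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clopen}]
Suppose that an irregular set exists, and take $B$, $M$ and $\theta$ from Lemma \ref{extremal}. The function $s_B$ is harmonic.

In the coordinates $(t,y)$ the equation $\partial G^-/\partial y=0$ defines an analytic curve in $\{G^->0\}$, with countably many irreducible components. By Proposition \ref{superharmonic}, the part of this curve where $G^-=s_B(t)$ projects onto $\HH_{r_0}$. It therefore has positive area in some irreducible component $\mathcal C$. Since $G^--s_B$ is harmonic on $\mathcal C$, it vanishes identically there. By \eqref{range} and Lemma \ref{discs}(ii), over compact subsets of $\HH_{r_0}$ the curve $\mathcal C$ stays away from $X_t$ and from $\partial D_t$. So it is proper over $\HH_{r_0}$, and defines a multisection $\chi_0$ such that
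$$
G^+=\re t,\qquad G^-=M\,\re\frac1{t-i\theta}\qquad\text{on }\chi_0(t).
$$

We now iterate backwards, and put
$$
\chi_n(\tau)=f^{-n}\Big(\chi_0\Big(i\theta+\frac{Md^n}{\tau+in}\Big)\Big).
$$
Since $d^n/n^2\to\infty$, these multisections are defined on any given compact subset of $\HH$ once $n$ is large. They all have the same degree, and on $\chi_n(\tau)$ we have
$$
G^-=\re\tau,\qquad G^+=\frac{M\re\tau}{|\tau+in|^2}.
$$
Hence the sequence is locally bounded. A normal limit $\chi$ is a multisection over $\HH$ with $\chi(\tau)\subset K^+\cap\{G^-=\re\tau\}$. By Theorem \ref{halfplane}, applied to the inverse map, $f^{-1}$ is unstably connected. This contradicts Theorem \ref{BS}(ii).
\end{proof}

\section{Proof of the main theorem}\label{section:proof}

We assume throughout this section that $J$ is connected. It remains to exclude continua in $\Psi$.

\begin{theorem}\label{unbridged}
If $|\delta|\le d^{-1/4}$ then $\Psi$ is totally disconnected.
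\end{theorem}

Put $r_2=r_0+1$. We first bound the mass of the low components of the sublevel sets.

\begin{lemma}\label{smallmass}
Let $|\delta|<1$. There exists $0<c<r_2/2$ such that for all $n\ge1$ and $\re t\in[r_2,r_2+1]$, every component of $\{G^-<c\,d^{-2n}\}\cap D_t$ has $\nu_t$-measure at most $d^{-n}$.
\end{lemma}

\begin{proof}
Let $Z=Z_{n,k}$. When $\re t=d^nr_2$ we have $Z(t)=K^-\cap f^n(D_{t_k})$, with $t_k$ as in \eqref{pieces}. Every bridge for $Z$ must cross $f^n(\partial D_{t_k})$, so $s_Z(t)\ge\frac34r_2d^{-n}$ by Lemma \ref{discs}(ii).

The function $s_Z$ is positive, superharmonic and $2\pi id^n$-periodic. The minimum principle on the strip $r_0<\re t<d^nr_2$ gives
$$
s_Z(t)\ge\tfrac34r_2d^{-n}\,\frac{\re t-r_0}{d^nr_2}\ge\tfrac34d^{-2n}\qquad\text{for }\re t\in[r_2,r_2+1].
$$
So with $c=1/2$ each of the components in question meets only one of the sets $Z_{n,k}(t)$. The lemma follows from \eqref{mass}.
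\end{proof}

\begin{proof}[Proof of Theorem \ref{unbridged}]
Suppose that a connected set $Y\subset\Psi$ contains two points $\psi\ne\psi'$. Let $\Omega$ be the closed disk with center $r_2+\frac12$ and radius $\frac12$. There is a $\rho>0$ such that $|w(\psi(t))-w(\psi'(t))|\ge\rho$ for all $t\in\Omega$.

Fix $t\in\Omega$ and put $\varepsilon=c\,d^{-2n}$. Write $g$ for $G^-|_{D_t}$, viewed as a function of $w$, and let $P$ be the component of $\{g<\varepsilon\}$ that contains $Y(t)$. For a regular value $b\in(0,\varepsilon)$ the curve $\gamma_b=P\cap\{g=b\}$ contains the boundary of a domain containing $Y(t)$, so its length is at least $\rho$. By Lemma \ref{smallmass},
$$
\int_{\gamma_b}|\nabla g|\,|\dd w|=2\pi\,\nu_t(P)\le2\pi d^{-n}.
$$
The coarea formula and the Cauchy--Schwarz inequality give
$$
\operatorname{area}(P)\ge\int_0^\varepsilon\int_{\gamma_b}\frac{|\dd w|}{|\nabla g|}\,\dd b\ge\frac{\varepsilon\rho^2}{2\pi d^{-n}}=\frac{c\rho^2}{2\pi}\,d^{-n}.
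$$
The disks $D_t$ with $t\in\Omega$ are disjoint, and $\dd x\wedge\dd y=\dd t\wedge\dd w$. Hence the set
$$
S_n=\{G^-<c\,d^{-2n}\}\cap\bigcup_{t\in\Omega}D_t
$$
has volume at least $c'd^{-n}$, where $c'>0$ does not depend on $n$. Since $f$ multiplies volume by $|\delta|^2$,
$$
\operatorname{vol}\big(f^{-2n}(S_n)\big)\ge c'\big(|\delta|^4d\big)^{-n}\ge c'.
$$
On the other hand
$$
f^{-2n}(S_n)\subset\{G^-<c,\ \ 0<G^+\le(r_2+1)d^{-2n}\}.
$$
The sets on the right are bounded and decrease to the empty set, so their volumes tend to zero. This is a contradiction.
\end{proof}

For hyperbolic maps we use the following proposition, which relies only on section \ref{section:background}.

\begin{proposition}\label{local}
Let $|\delta|\le1$. If $\Phi$ is locally injective then it is injective.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the set of pairs $(\psi,\psi')$ of distinct points in a common fiber of $\Psi$, and suppose that $\mathcal P\ne\emptyset$. By local injectivity $\mathcal P$ does not accumulate on the diagonal, so it is compact. Put $\alpha=\log(d/|\delta|)/\log d>0$, and define on $\mathcal P\times\HH_{r_0}$ the continuous function
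$$
u(\psi,\psi',t)=\log\big|w(\psi(t))-w(\psi'(t))\big|+\alpha\log\re t .
$$
We have $u(T\psi,T\psi',t)=u(\psi,\psi',t+2\pi i)$. For $\re t>d\cdot r_0$, equation \eqref{affine} and the choice of $\alpha$ give
$$
u(F_{1,k}\psi,F_{1,k}\psi',t)=u\Big(\psi,\psi',\frac{t+2\pi ik}d\Big).
$$
The set $\mathcal P$ is invariant under $T$ and is the union of its images under the maps $F_{1,k}$. Hence every value of $u$ is taken at a point with $2r_0\le\re t\le2d\cdot r_0$ and $0\le\operatorname{Im}t\le2\pi$. So $u$ attains its minimum.

For a fixed pair the first term of $u$ is harmonic in $t$, and therefore $\Delta_tu=-\alpha/(\re t)^2<0$. This is impossible at a minimum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We saw in section \ref{section:background} that it suffices to prove injectivity. If $f$ is hyperbolic, then $\Phi$ is locally injective by Theorem \ref{BS}(iv), and Proposition \ref{local} applies. If $|\delta|\le d^{-1/4}$, then the fibers of $\Psi$ are connected by Theorem \ref{clopen}, and so they are points by Theorem \ref{unbridged}.
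\end{proof}

\end{document}
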